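\documentclass[11pt, oneside, reqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\hh}{\mathfrak H}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{Berry's Logarithm and Central Limit Theorems for\\ Nodal Domain Counts of Random Plane Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nodal domains of Berry's random plane wave contained in a disc of radius $R\to+\infty$. Each of them has circumradius at least $j$, the first zero of the Bessel function $J_0$. We prove that, for every $\rho>j$ close enough to $j$, the number of domains of circumradius at least $\rho$ satisfies a Central Limit Theorem. Its variance is of larger order than the area, which cannot happen in the Bogomolny--Schmit percolation model. The domains left out are an arbitrarily small fraction of the total; their number has variance asymptotic to a positive multiple of $R^2\log R$ and is asymptotically fully correlated with the nodal length. More generally, nodal domains counted with a weight depending on their shape are asymptotically Gaussian for all admissible weights outside a proper linear subspace. The endpoint $\rho=j$ remains open.

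\begin{itemize}
\item \textbf{Keywords and Phrases:} Random plane waves; Nodal domains; Berry's cancellation; Bogomolny--Schmit model; Central Limit Theorems.
\item \textbf{AMS Classification:} 60G60; 60F05, 60D05, 35P20.
\end{itemize}
\end{abstract}

\section{Introduction}

\subsection{Background and motivations}

The fluctuations of \emph{local} geometric functionals of Gaussian fields are by now well understood. For the excursion area of fields on $\mathbb S^2\times\R$, Marinucci, Rossi and Vidotto \cite{MRV} showed that the variance rate and the limiting law can both change at level zero, where the second Wiener chaos drops out. This is a form of \emph{Berry's cancellation}, first found for the nodal length of random plane waves: in a disc of radius $R$ that length has variance of order $R^2\log R$ \cite{Ber02}, is asymptotically Gaussian \cite{NPR}, and is fully correlated in the limit with the integral of the fourth Hermite polynomial of the field \cite{MRW,Vid}. See \cite{GPS,Gro} for recent developments.

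Much less is known about the most studied \emph{non-local} functional, the number of nodal domains. Bogomolny and Schmit \cite{BS} modelled the nodal domains of the random plane wave by the clusters of critical bond percolation, and predicted a mean and a variance both proportional to the area. Nazarov and Sodin \cite{NS09,NS16} proved the law of large numbers, which was extended to domains of given topology or area in \cite{SW,BW}. For the variance there is a lower bound by a small power, on the sphere \cite{NS20}, and the upper bound $O(R^{7/2})$ \cite{BMMcov}; at many non-zero levels there is a lower bound of order $R^3$ \cite{BMM22}. Limit theorems for component counts are available for smooth fields with fast decay of correlations \cite{BMM24,McA} and for the discrete Gaussian free field \cite{MM}. These methods do not apply to the random plane wave, whose covariance decays like $|x|^{-1/2}$ and whose spectral measure is singular.

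In this paper we prove Central Limit Theorems for nodal domain counts of the random plane wave, and we show that Berry's logarithm is present in these counts as well.

\subsection{Random plane waves}

The random plane wave is the centered Gaussian field $f$ on $\R^2$ with $\E[f(x)f(y)]=J_0(|x-y|)$. It solves $\Delta f+f=0$, and almost surely $0$ is a regular value of $f$.

\subsubsection{Spectral representation}

Let $\T=\R/2\pi\mathbb Z$ with its uniform probability measure, $k_\theta=(\cos\theta,\sin\theta)$ and $e_x(\theta)=e^{ik_\theta\cdot x}$. Let $Z$ be an isonormal Gaussian process on the real Hilbert space
\[
\hh=\{h\in L^2(\T;\mathbb C):\ h(\theta+\pi)=\overline{h(\theta)}\},
\]
extended by complex linearity to $L^2(\T;\mathbb C)$. We take $f(x)=Z(e_x)$. In polar coordinates,
\begin{equation}\label{bessel}
f=\sum_{m\in\mathbb Z}a_mJ_m(r)e^{im\varphi},\qquad a_m=i^mZ(e^{-im\theta}).
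\end{equation}
Here $a_{-m}=(-1)^m\overline{a_m}$, and $a_0,a_1,\dots$ are independent standard Gaussian variables, $a_0$ real and the others complex.

For a functional $F=F(f)$ we write $F(x)=F(f(x+\cdot))$. We denote by $F[q]$ its projection on the $q$-th Wiener chaos and by $I_q$ the multiple Wiener integral. If $F[q]=I_q(g)$, then
\begin{equation}\label{varq}
\Var\Big(\int_{B_R}F[q](x)\,dx\Big)=q!\int_{\T^q}|g|^2\,\big|\omega_R(k_{\theta_1}+\dots+k_{\theta_q})\big|^2,\qquad
\omega_R(\xi):=\int_{B_R}e^{i\xi\cdot x}dx,
\end{equation}
where $B_R=B(0,R)$. Recall that $|\omega_R(\xi)|^2\le C\min(R^4,R|\xi|^{-3})$.

\subsubsection{Weighted counts}

A \emph{nodal domain} is a connected component of $\{f\ne0\}$. A bounded nodal domain $\Omega$ has first Dirichlet eigenvalue $1$. Let $j=2.4048\ldots$ be the first positive zero of $J_0$, and let $\rad\Omega$ be the radius of the smallest closed disc containing $\Omega$. By the Faber--Krahn inequality,
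\begin{equation}\label{FK}
\operatorname{area}(\Omega)\ge\pi j^2,\qquad \rad\Omega\ge j .
\end{equation}

A \emph{weight} is a bounded measurable function $w$ of bounded planar domains that is invariant under rigid motions. We call it \emph{regular} if there are $C,a>0$ such that
\[
|w(\Phi(\Omega))-w(\Omega)|\le C(1+\diam\Omega)^C\eta^a
\]
for every diffeomorphism $\Phi$ of $\R^2$ with $\|\Phi-\mathrm{id}\|_{C^1}\le\eta\le1/2$. Constants, bounded functions of the number of holes, and bounded H\"older functions of the area are regular.

\begin{condition}\label{adm}
The weight $w$ is \emph{admissible}, that is, a finite linear combination of regular weights and of indicators $w_\rho:=\mathbf 1_{\rad<\rho}$, $\rho>j$.
\end{condition}

We call $w$ \emph{local} if it vanishes on all domains of sufficiently large diameter. Our statistics are
\[
\mathcal W_R(w):=\sum_{\Omega\subset B_R}w(\Omega),\qquad \sigma_R(w)^2:=\Var\mathcal W_R(w),
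\]
where the sum runs over nodal domains.

\medskip
\noindent\textbf{Some conventions}. Constants $C,c>0$ are not kept fixed between occurrences. They may depend on the weight and on integrability exponents, but never on $R\ge1$ or on the scales $r,\ell,s,\delta$. We write $\|\cdot\|_p$ for the norm of $L^p(\P)$, $\widetilde Y=(Y-\E Y)/\sqrt{\Var Y}$, and $d_W$ for the Wasserstein distance. For a closed subspace $V\subset\hh$, $\E_V$ is the conditional expectation given $\{Z(h):h\in V\}$, and $Y$ is \emph{$V$-measurable} if $\E_VY=Y$.

\section{Main results}

Let
\[
\mathcal N_R(\rho):=\#\{\Omega\subset B_R:\rad\Omega\ge\rho\},\qquad
\mathcal S_R(\rho):=\#\{\Omega\subset B_R:\rad\Omega<\rho\}.
\]
By \eqref{FK}, $\mathcal N_R(j)$ is the total number of nodal domains in $B_R$.

\subsection{Domains above a threshold}

\begin{theorem}\label{uno}
There exists $\rho_0>j$ such that, for every $\rho\in(j,\rho_0)$,
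\[
\lim_{R\to\infty}\frac{\Var\mathcal N_R(\rho)}{R^2}=+\infty,\qquad
\limsup_{R\to\infty}\frac{\Var\mathcal N_R(\rho)}{R^2\log R}>0,
\]
and $\widetilde{\mathcal N}_R(\rho)$ converges in distribution to a standard Gaussian random variable.
\end{theorem}

\begin{remark}
The count $\mathcal N_R(\rho)$ includes domains of all sizes up to $R$, and no percolation hypothesis is made. By Theorem \ref{due} below, the fraction of domains it omits is smaller than any power of $\rho-j$. In independent bond percolation, changing one bond changes the number of clusters above any size threshold by a bounded amount, so by the Efron--Stein inequality its variance is at most proportional to the area. Theorem \ref{uno} shows that this variance law fails for nodal domains.
\end{remark}

\subsection{Domains below a threshold}

Let $H_4(u)=u^4-6u^2+3$, and let $\mathcal L_R$ be the length of $\{f=0\}\cap B_R$.

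\begin{theorem}\label{due}
For every local admissible weight there is a real number $\kappa(w)$, depending linearly on $w$, such that
\begin{equation}\label{red}
\Big\|\mathcal W_R(w)-\E\mathcal W_R(w)-\kappa(w)\int_{B_R}H_4(f(x))\,dx\Big\|_2=o\big(R\sqrt{\log R}\big),
\end{equation}
and $\sigma_R(w)^2=(72\,\kappa(w)^2+o(1))R^2\log R$.

Let $\rho=j+\eps$ and $\nu(\rho):=\lim_{R\to\infty}\E\mathcal S_R(\rho)/(\pi R^2)$. As $\eps\downarrow0$, we have $0<\nu(\rho)=O(\eps^A)$ for every $A$, and
\begin{equation}\label{kappa}
\kappa(w_\rho)\sim-\frac{\nu(\rho)}6\Big(\frac{\log(1/\eps)}{\log\log(1/\eps)}\Big)^2 .
\end{equation}
In particular, for every $\rho>j$ close enough to $j$, the variance of $\mathcal S_R(\rho)$ is asymptotic to a positive multiple of $R^2\log R$, and $\Corr(\mathcal S_R(\rho),\mathcal L_R)\to1$.
\end{theorem}

\subsection{General weights}

\begin{theorem}\label{tre}
There is an absolute constant $c>0$ such that, for every admissible weight and whenever $\sigma_R(w)>0$,
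\begin{equation}\label{dW}
d_W\big(\widetilde{\mathcal W}_R(w),N(0,1)\big)\le C\Big(\frac R{\sigma_R(w)}\Big)^c .
\end{equation}
Moreover, there is a proper linear subspace $\mathcal E$ of the space of admissible weights such that $\sigma_R(w)/R\to+\infty$ for every $w\notin\mathcal E$. For all such $w$, $\widetilde{\mathcal W}_R(w)$ is asymptotically standard Gaussian.
\end{theorem}

\section{Outline of the paper}

\subsection{Overview of the proofs}

Errors of size $O(R)$ in $L^2(\P)$ are harmless throughout.

In \S\ref{secdens} we write $\mathcal W_R(w)$ as the integral of a stationary density $G$. We show that $G$ is determined, up to an error $s^{-\gamma}$ with $\gamma>1$, by $O(s)$ Gaussian variables. The strict inequality $\gamma>1$ is essential, and it requires a power saving in the number of large domains. For this we combine the stability and isoperimetry argument of \cite{NS09} with the invariance of $f$ under a quarter turn, and then use a multiscale argument modelled on Aizenman and Burchard \cite{AB}.

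In \S\ref{secchaos} we prove Berry's cancellation of the second chaos, and we analyse the fourth chaos, which defines $\mathcal E$ and $\kappa$.

We cannot show that finitely many chaoses carry the variance of a non-local count. In \S\ref{secsect} we therefore split the \emph{directions} of the waves into sectors. Transversal sectors interact only at order $R$, so the count is essentially a sum of independent contributions of narrow sectors. The bilinear estimate and the Whitney decomposition used there come from Fourier restriction theory, see \cite{TVV}.

In \S\ref{secround} we prove \eqref{kappa}. Around a nearly circular domain, $f$ is close to a multiple of $J_0$, the barrier used in \cite{NS09,IR}. This forces many coefficients in \eqref{bessel} to be almost zero, and $\kappa$ becomes computable. The theorems are deduced in \S\ref{secproofs}, and three technical lemmas are proved in the Appendix.

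\subsection{Discussion}

For $\rho>j$ close to $j$, the picture is as follows.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
statistic & variance & limiting law\\ \hline
$\mathcal S_R(\rho)$ & $\sim72\kappa(w_\rho)^2R^2\log R$ & Gaussian\\ \hline
$\mathcal N_R(\rho)$ & $\gg R^2$, and not $o(R^2\log R)$ & Gaussian\\ \hline
$\mathcal W_R(w)$, $w\notin\mathcal E$ & $\gg R^2$ & Gaussian\\ \hline
$\mathcal N_R(j)$ & not determined & Gaussian if $\Var\gg R^2$\\ \hline
\end{tabular}
\end{center}
We do not know whether the constant weight lies in $\mathcal E$. Thus we neither prove a Central Limit Theorem for the total count $\mathcal N_R(j)$, nor disprove the prediction of \cite{BS} for its variance. If that prediction holds, it is destroyed by removing an arbitrarily small fraction of the domains. Our results concern the plane; we do not treat spherical harmonics.

\section{Stationary densities}\label{secdens}

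The following facts are standard; see the Appendix.

\begin{lemma}\label{basic}
\emph{(a)} $\|f\|_{C^2(B_1)}$ has Gaussian tails, and $\mathcal L_1$ has finite moments of all orders.

\emph{(b)} $\P(\exists x\in B_1:\ |f(x)|\le\tau,\ |\nabla f(x)|\le\tau)\le C\tau^{1/2}$.

\emph{(c)} $\int_{B_R}|\langle h,e_x\rangle|^2dx\le CR\|h\|^2$ for every $h\in L^2(\T)$.
\end{lemma}

\subsection{Large nodal domains}

\begin{lemma}\label{cross}
Let $Q$ be a square of side $\ell$. The probability that $Q$ contains at least $\ell^{0.99}$ disjoint nodal arcs joining two given opposite sides is $O(\ell^{-A})$ for every $A$.
\end{lemma}

\begin{proof}
We may take $Q=[-\ell/2,\ell/2]^2$. A \emph{site} is a point of $\mathbb Z^2$ within distance $1$ of $Q$. Let $E_1$ be the event that there are at least $\ell^{0.99}$ disjoint left-right nodal arcs in $Q$, and that the nodal length in $B(z,4)$ is at most $\ell^{0.01}$ for every site $z$. By Lemma \ref{basic}(a), it is enough to bound $\P(E_1)$. Let $E_2$ be the image of $E_1$ under a quarter turn, and suppose that $\P(E_1)=\P(E_2)\ge\ell^{-A}$ with $\ell$ large.

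Put $\tau=\ell^{-1/8}$. By the Gaussian isoperimetric inequality \cite{Bor}, for $i=1,2$, with probability at least $0.9$ the field differs from an element of $E_i$ by a function $x\mapsto\langle h,e_x\rangle$ with $h\in\hh$ and $\|h\|^2\le C\log\ell$. Using also Lemma \ref{basic}(a),(b) and Markov's inequality, we find functions $f_0$, $f_1\in E_1$ and $f_2\in E_2$ such that:
\begin{itemize}
\item both $g_i=f_i-f_0$ are of the above form;
\item $|\nabla^2f_0|\le\tau^{-1/2}$ on $Q$;
\item at most $C\ell^2\tau^{1/2}$ of the discs $B(z,3)$ contain a point where $|f_0|,|\nabla f_0|\le\tau$.
\end{itemize}
Call a site $z$ \emph{bad} if $B(z,3)$ contains such a point, or is not contained in $Q$, or $\|g_i\|_{C^1(B(z,3))}>\tau^3$ for some $i$. Lemma \ref{basic}(c), applied to the derivatives of $g_i$, and Sobolev's inequality give $\sum_z\|g_i\|^2_{C^1(B(z,3))}\le C\ell\log\ell$. Hence there are at most $C\ell^{31/16}$ bad sites.

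Let $\alpha_1$ be a left-right nodal arc of $f_1$ and $\alpha_2$ a top-bottom nodal arc of $f_2$. We claim that both meet $B(z,2)$ for one and the same bad site $z$. Suppose that $y\in\alpha_1$ is within distance $1$ of a good site. Then $|f_0(y)|\le\tau^3$, so $|\nabla f_0(y)|>\tau$; also $|f_2(y)|\le2\tau^3$. Consider the square of side $\tau^{7/4}$ centered at $y$ with a side parallel to $\nabla f_0(y)$. On it, $\nabla f_2=\nabla f_0(y)+O(\tau^{5/4})$. So the zero set of $f_2$ in this square is a single arc, which passes within $C\tau^2$ of $y$. If $\alpha_2$ meets the square, it contains that arc. Therefore
\[
\dist(y,\alpha_2)<\tfrac12\tau^{7/4}\quad\Longrightarrow\quad\dist(y,\alpha_2)\le C\tau^2 .
\]
Now start at a point of $\alpha_1\cap\alpha_2$ and move $y$ along $\alpha_1$. By continuity, $\dist(y,\alpha_2)\le C\tau^2$ up to the first time that $y$ is within distance $1$ of a bad site, which happens at the latest on $\partial Q$. This proves the claim.

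Each disc $B(z,2)$ meets at most $\ell^{0.01}$ arcs of each of the two families. Counting pairs $(\alpha_1,\alpha_2)$, we get $\ell^{1.98}\le C\ell^{31/16+0.02}$, which is false for large $\ell$.
\end{proof}

\begin{proposition}\label{large}
Let $\Lambda_r$ be the number of nodal domains in $B_{8r}$ of diameter at least $r\ge1$, and let $\beta=10^{-5}$. Then $\|\Lambda_r\|_p\le Cr^{1-\beta}$ for every $p<\infty$.
\end{proposition}

\begin{proof}
An \emph{$\ell$-step} is a nodal arc that starts at a point $x$ and ends at its first point $y$ at distance $\ell$ from $x$. It is \emph{straight} if it stays within $\ell/20$ of the line $xy$. Starting from $x$, cut an $\ell$-step into $n$ consecutive $(\ell/1000)$-steps and an incomplete remainder. Then $|x-z|+|z-y|\le(n+3)\ell/1000$ for every point $z$ of the arc. If the step is not straight, the left side exceeds $\ell\sqrt{1.01}$ for some $z$, and so $n\ge1001$.

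Choose one $(r/2)$-step on the outer boundary of each domain counted by $\Lambda_r$; these boundaries are disjoint. Cut the steps recursively. We obtain $n_i$ non-overlapping steps at scale $\ell_i=1000^{-i}r/2$, with $n_0=\Lambda_r$. We may assume $r$ large, and we stop at the last index $I$ with $\ell_I\ge\sqrt r$.

A straight $\ell_i$-step in $B_{8r}$ crosses, between two prescribed opposite sides, one of $C(r/\ell_i)^2$ deterministic squares of side $\ell_i/2$ (take centers and orientations in suitable nets). By Lemma \ref{cross}, outside an event of probability $O(r^{-A})$, at most $Cr^2\ell_i^{-1.01}$ of our $\ell_i$-steps are straight, for each $i\le I$. Then
\[
n_i\ell_i\le\frac{1000}{1001}\,n_{i+1}\ell_{i+1}+Cr^{2-0.005}\quad(i<I),\qquad n_I\ell_I\le\mathcal L_{8r}.
\]
Since $(1000/1001)^I\le Cr^{-\beta}$, we get $r\Lambda_r\le Cr^{-\beta}(\mathcal L_{8r}+r^2)$. Finally, $\|\mathcal L_{8r}\|_p\le Cr^2$, and on the exceptional event $\Lambda_r\le Cr^2$ by \eqref{FK}.
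\end{proof}

\subsection{The density and its approximations}

Let $\psi(x)=\frac3\pi(1-|x|)_+$, a probability density on $\R^2$. Write $c_\Omega$ for the barycenter and $d_\Omega$ for the diameter of $\Omega$. Given an admissible weight and $t\in(0,1]$, set
\begin{equation}\label{defG}
G:=\sum_{\Omega\text{ bounded}}\frac{w(\Omega)}{(td_\Omega)^2}\,\psi\Big(\frac{c_\Omega}{td_\Omega}\Big).
\end{equation}
The parameter $t$ is fixed, and constants may depend on it unless we say otherwise; it will be useful in \S\ref{secround}. Let $G^{(r)}$ be the same sum with the extra factor $\min\{1,(2-d_\Omega/r)_+\}$. Both functionals are unchanged if $f$ is rotated or multiplied by a non-zero real number.

\begin{lemma}\label{dens}
For every $p<\infty$, the series \eqref{defG} converges in $L^p$, and
\[
\|G-G^{(r)}\|_p\le Cr^{-1-\beta},\qquad \Big\|\mathcal W_R(w)-\int_{B_R}G(x)\,dx\Big\|_p\le CR .
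\]
\end{lemma}

\begin{proof}
Group the domains by $d_\Omega\in[r,2r)$, with $r$ dyadic. Such a group contributes at most $Cr^{-2}\Lambda_r$ to $G$, which gives convergence and the first bound. A domain contributes equally to $\mathcal W_R(w)$ and to the integral unless $\big||c_\Omega|-R\big|\le d_\Omega$. For $r\le R$, cover $\partial B_R$ by $CR/r$ discs of radius $r$; by Proposition \ref{large} the group contributes at most $CRr^{-\beta}$ to the norm of the difference. For $r>R$ it contributes at most $C(R/r)^2\|\Lambda_r\|_p$. Now sum over $r$.
\end{proof}

For a closed subspace $V\subset\hh$, let $f_V=\E_Vf$; this is again a solution of the Helmholtz equation. The next lemma is proved in the Appendix.

\begin{lemma}\label{stab}
Suppose that $\dist(\partial_x^\alpha e_x,V)\le\eta$ for all $x\in B_{7r}$ and $|\alpha|\le4$. Then
\[
\|G^{(r)}(f)-G^{(r)}(f_V)\|_p\le C(r/t)^C\eta^{c/p}.
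\]
The constants do not depend on $V$ or $t$, and they are uniform over the weights $w_\rho$ with $j<\rho\le3$.
\end{lemma}

We use two families of subspaces. Let $\mathcal T_s\subset\hh$ consist of the trigonometric polynomials of degree at most $s$. For $s=1,2,4,\dots$, let $V_s\subset\hh$ consist of the functions that are polynomials in $\theta$ of degree less than $n_0$ on each arc $[\pi i/s,\pi(i+1)/s)$, as in \cite{Alp}.

\begin{proposition}\label{approx}
Let $\gamma=1+\beta/2$. For every $p<\infty$ one can choose $n_0$ so that, for $V=V_s$ and for $V=\mathcal T_s$,
\begin{equation}\label{rate}
\|G-\E_VG\|_p\le2\|G-G^{(r)}(f_V)\|_p\le Cs^{-\gamma},
\end{equation}
with a suitable $r=r(s)$. If $w$ is local, this holds with any prescribed exponent $\gamma$. For $w=w_\rho$, uniformly in $\rho\in(j,3]$ and $t$,
\begin{equation}\label{exprate}
\|G-\E_{\mathcal T_s}G\|_2\le Ct^{-C}e^{-cs}.
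\end{equation}
\end{proposition}

\begin{proof}
The first inequality holds because $G^{(r)}(f_V)$ is $V$-measurable. For $x\in B_{7r}$, the $n_0$-th derivative in $\theta$ of $\partial^\alpha_xe_x$ is $O(r^{n_0})$. So for both families Lemma \ref{stab} applies with $\eta=C(r/s)^{n_0}$. Take $r=s^{1-\beta/4}$ and $n_0$ large, and use Lemma \ref{dens}. If $w$ is local, then $G=G^{(r)}$ for a fixed $r$; in this case analyticity in $\theta$ allows $\eta=Ce^{-s}$ for $\mathcal T_s$.
\end{proof}

\section{Chaotic projections}\label{secchaos}

Since $G$ is even, its odd chaotic projections vanish.

\subsection{Second order chaotic projections}

\begin{proposition}[Berry's cancellation]\label{second}
$\Var\big(\int_{B_R}G[2](x)\,dx\big)\le CR^2$.
\end{proposition}

\begin{proof}
By rotation invariance, $G[2]=\sum_m\lambda_m(|a_m|^2-1)$ with $\lambda_m=\lambda_{-m}$. By \eqref{rate} and Cauchy--Schwarz, $\sum_{s<|m|\le2s}|\lambda_m|\le Cs^{-1/2}$.

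The variable $A_s=\sum_{|m|\le s}|a_m|^2$ is the squared norm of a standard Gaussian vector in $\R^{2s+1}$, and $G^{(r)}(f_{\mathcal T_s})$ depends only on the direction of that vector. The two are therefore independent, and \eqref{rate} gives
\[
\Big|2\sum_{|m|\le s}\lambda_m\Big|=|\operatorname{Cov}(G,A_s)|\le Cs^{1/2-\gamma}.
\]
Thus $\sum_m\lambda_m=0$. With $\alpha=\theta_2-\theta_1-\pi\in(-\pi,\pi]$, the kernel of $G[2]$ is
\[
\sum_m\lambda_m\cos m\alpha=\sum_m\lambda_m(\cos m\alpha-1)=O(|\alpha|^{1/2}).
\]
As $|k_{\theta_1}+k_{\theta_2}|\ge c|\alpha|$, \eqref{varq} bounds the variance by $C\int_0^\pi\alpha\min(R^4,R\alpha^{-3})\,d\alpha\le CR^2$.
\end{proof}

\subsection{Fourth order chaotic projections}

Write $G[4]=I_4(g)$, with $g$ symmetric. By \eqref{rate} for $\mathcal T_s$, the kernel $g$ belongs to a Sobolev space on $\T^4$ of order larger than $1$. By Sobolev's embedding in two variables, the map
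\begin{equation}\label{trace}
(u,v)\longmapsto\big[(\theta,\theta')\mapsto g(\theta,\theta+\pi+u,\theta',\theta'+\pi+v)\big]
\end{equation}
is continuous from $\T^2$ to $L^2(\T^2)$. For $t=1$, let $Q_w$ be its value at $(0,0)$, and define
\[
\mathcal E:=\Big\{w:\ \int_{\T^2}\frac{|Q_w(\theta,\theta')|^2}{|\sin(\theta-\theta')|}<+\infty\Big\}.
\]
This is a linear subspace, since $Q_w$ is linear in $w$.

\begin{proposition}\label{lower}
If $w\notin\mathcal E$ and $t=1$, then $R^{-2}\Var\big(\int_{B_R}G[4](x)\,dx\big)\to+\infty$.
\end{proposition}

\begin{proof}
In \eqref{varq} use the coordinates of \eqref{trace}, with $(u,v)$ replaced by $(u,v)/R$. We have $\omega_R(\xi)=R^2\omega_1(R\xi)$, and $R\sum_ik_{\theta_i}\to-uk_{\theta+\pi/2}-vk_{\theta'+\pi/2}$ locally uniformly. Restrict the integral to $|u|,|v|\le K$, let $R\to\infty$, and then let $K\to\infty$. The lower limit of the normalized variance is at least
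\[
c\int_{\T^2}|Q_w|^2\int_{\R^2}|\omega_1(uk_{\theta+\pi/2}+vk_{\theta'+\pi/2})|^2\,du\,dv
=c'\int_{\T^2}\frac{|Q_w|^2}{|\sin(\theta-\theta')|}.\qedhere
\]
\end{proof}

If $w$ is local, Proposition \ref{approx} shows that $g$ is smooth. We then set
\begin{equation}\label{defkappa}
\kappa:=g(\theta,\theta+\pi,\theta,\theta+\pi).
\end{equation}
By rotation invariance this number does not depend on $\theta$. It is real, because adding $\pi$ to all the variables conjugates $g$. For $t=1$, continuity of $Q_w$ gives
\begin{equation}\label{Ekappa}
w\text{ local and }w\in\mathcal E\quad\Longrightarrow\quad\kappa=0 .
\end{equation}

\begin{proposition}\label{fourth}
We have $\Var\big(\int_{B_R}H_4(f(x))\,dx\big)\sim72R^2\log R$. If $w$ is local, then
\[
\Var\Big(\int_{B_R}\big(G[4](x)-\kappa H_4(f(x))\big)\,dx\Big)=o(R^2\log R).
\]
\end{proposition}

\begin{proof}
Let $\mu_R$ be the measure on $\T^4$ with density $|\omega_R(\sum_ik_{\theta_i})|^2$. Since $H_4(f(0))=I_4(1)$, the two variances are $24\mu_R(\T^4)$ and $24\int|g-\kappa|^2d\mu_R$. From $J_0(r)=\sqrt{2/(\pi r)}\cos(r-\pi/4)+O(r^{-3/2})$ we get
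\[
\mu_R(\T^4)=\int_{B_R\times B_R}J_0(|x-y|)^4dx\,dy\sim3R^2\log R .
\]
Fix a small $\eta>0$. The map $(\theta,\theta')\mapsto k_\theta+k_{\theta'}$ has Jacobian $|\sin(\theta-\theta')|$ and is at most two-to-one where this is non-zero. Hence the set where $|\sin(\theta_i-\theta_l)|\ge\eta$ for some $i,l$ has mass at most $C\eta^{-1}\int_{\R^2}|\omega_R|^2=C\eta^{-1}R^2$. Outside this set the four vectors are almost collinear, and there are two cases. Either $|\sum_ik_{\theta_i}|\ge1$, which accounts for mass $O(R)$; or the point is within $C\eta$ of a permutation of $(\theta,\theta+\pi,\theta,\theta+\pi)$, and then $|g-\kappa|\le C\eta$. Let $R\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Sector decompositions}\label{secsect}

In this section we study $X:=\int_{B_R}F(x)\,dx$ for a general functional $F$.

\begin{condition}\label{condF}
The functional $F$ is rotation invariant, has all moments, and has no chaotic components of order less than $q$. There is $\gamma$ with $1<\gamma<(q-1)/2$ such that, for every $p<\infty$ and a suitable $n_0=n_0(p)$, $\|F-\E_{V_s}F\|_p\le Cs^{-\gamma}$.
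\end{condition}

We put $\iota=(\gamma-1)/2$. We fix $p\ge2$, set $p'=p(1+\frac1{2\iota})$, and take $n_0=n_0(p')$.

For $\delta=1,\frac12,\frac14,\dots$, a \emph{sector of width $\delta$} is a set $U=[\pi i\delta,\pi(i+1)\delta)+\{0,\pi\}\subset\T$. If $A$ is a union of sectors, let $\hh_A$ consist of the elements of $\hh$ supported in $A$, and put
\[
\E_A:=\E_{\hh_A},\qquad\Delta_A:=\mathrm{Id}-\E_{\T\setminus A},\qquad X_A:=\E_AX .
\]
These operators commute with each other and with translations. If $A$ is a union of sectors of width $1/s$, they also commute with $\E_{V_s}$. As $U$ ranges over the sectors of a given width, the variables $X_U$ are centered, independent and identically distributed.

\subsection{Gaussian inequalities}

We use three known results.
\begin{itemize}
\item \emph{Hypercontractivity} \cite[Chapters 4 and 5]{Jan}. Let $Y$ have no chaotic components of order less than $q$, and let $\Gamma(T)$ be the second quantization of a contraction $T$ of $\hh$. Then $\|\Gamma(T)Y\|_2\le\|T\|^q\|Y\|_2$, and $\|\Gamma(T)Y\|_{p'}\le C\|T\|^q\|Y\|_{p'}$. The latter follows from Nelson's theorem if $\|T\|\le(p'-1)^{-1/2}$, and from contractivity otherwise.

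\item \emph{Meyer's inequalities} \cite[Chapter 4]{Shi}. Let $\mathcal R=D(-L)^{-1/2}$, where $D$ is the Malliavin derivative and $L$ the Ornstein--Uhlenbeck operator. For a centered Hilbert-valued $Y$ and $1<p<\infty$, we have $c_p\|Y\|_p\le\|\mathcal RY\|_p\le C_p\|Y\|_p$. If $Y$ is real and $V$-measurable, then $\mathcal RY$ is $V$-measurable and takes values in $V$. We write $\mathcal R_A$ for this operator acting on the variables of $\hh_A$ only.

\item \emph{The geometric Brascamp--Lieb inequality}, in the form given in \cite{CDP}. Let $P_i$ be orthogonal projections of finite rank and $c_i>0$, with $\sum_ic_iP_i\le\mathrm{Id}$. If each $Y_i$ is measurable with respect to the range of $P_i$, then $\E\exp(\sum_ic_iY_i)\le\prod_i(\E e^{Y_i})^{c_i}$.
\end{itemize}

Let $A$ be a union of sectors of width $1/s$. Denote by $P_x^A$ the orthogonal projection onto $e_x\cdot(V_s\cap\hh_A)$, and put $P_x=P_x^\T$. If $Y$ is $V_s$-measurable, then $Y(x)$ is measurable with respect to the range of $P_x$.

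\begin{lemma}\label{mult}
\emph{(a)} $\int_{B_R}P_x\,dx\le CRs\,\mathrm{Id}$.

\emph{(b)} If $|\sin(\theta-\theta')|\ge\eta$ on $A\times B$, then $\int_{\R^2}P_x^A\otimes P_x^B\,dx\le Cs^2\eta^{-1}\mathrm{Id}$.

\emph{(c)} If $Y\ge0$ is $V_s$-measurable and $K>0$, then
\[
\Big\|\int_{B_R}Y(x)\,dx\Big\|_{p/2}\le C\big(R^2\,\E Y+RsK+R^2\|Y\mathbf 1_{Y>K}\|_{p/2}\big).
\]
\end{lemma}

\begin{proof}
The complexification of $V_s$ has an orthonormal basis of functions $u$ with $|u|\le C\sqrt s$, each supported on one arc of length $\pi/s$, with $n_0$ functions per arc. We have $\|P_xh\|^2=\sum_u|\langle h\bar u,e_x\rangle|^2$, so (a) follows from Lemma \ref{basic}(c).

For (b), let $h\in L^2(\T^2)$, and let $u,u'$ be basis functions supported in $A,B$. The change of variables $\xi=k_\theta+k_{\theta'}$ and Plancherel's theorem give
\[
\int_{\R^2}|\langle h,e_xu\otimes e_xu'\rangle|^2dx\le C\eta^{-1}\|h\cdot(u\otimes u')\|^2 .
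\]
Now sum over $u,u'$.

For (c), let $\lambda=CRs$ be the constant in (a), and $S=(\lambda K)^{-1}\int_{B_R}\min(Y(x),K)\,dx$. Apply the Brascamp--Lieb inequality to Riemann sums and pass to the limit. Since $e^y\le1+2y$ on $[0,1]$, we get $\E e^S\le e^\mu$ with $\mu=2\pi R^2\E Y/(\lambda K)$. Hence $\|S\|_{p/2}\le\mu+C$. The part $Y\mathbf 1_{Y>K}$ is handled by Minkowski's inequality.
\end{proof}

\subsection{Interaction between sectors}

\begin{lemma}\label{pieces}
Let $U$ be a sector of width $\delta$. Then $\E_UF=\sum_{s\ge1/\delta}F_s$, where $s$ is dyadic, $F_s$ is centered and $V_s$-measurable, and
\[
\|F_s\|_{p'}\le Cs^{-\gamma},\qquad\|F_s\|_2\le C\delta^{1/2}s^{-\gamma}.
\]
In particular, $\|X_U\|_p\le CR^2\delta^\gamma$.
\end{lemma}

\begin{proof}
Let $D_1=\E_{V_1}F$ and $D_s=(\E_{V_s}-\E_{V_{s/2}})F$, so that $\|D_s\|_{p'}\le Cs^{-\gamma}$. As $J$ ranges over the sectors of a width $\delta'\ge2/s$, the variables $\E_JD_s$ are mutually orthogonal projections of $D_s$. By rotation invariance they have the same norm. Hence
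\begin{equation}\label{bess}
\|\E_JD_s\|_2\le C\sqrt{\delta'}\,s^{-\gamma}.
\end{equation}
So we may take $F_s=\E_UD_s$ for $s>1/\delta$. It remains to bound $F_{1/\delta}:=\sum_{s\le1/\delta}\E_UD_s=\E_U\E_{V_{1/\delta}}F$.

For $s\le1/\delta$, let $J\supset U$ be the sector of width $\min(1,2/s)$, and let $T$ be the projection onto $V_s$ followed by multiplication by $\mathbf 1_U$. Then $\|T\|\le C(s\delta)^{1/2}$ and $\E_UD_s=\Gamma(T)\E_JD_s$. Hypercontractivity and \eqref{bess} give
\[
\|\E_UD_s\|_{p'}\le C(s\delta)^{q/2}s^{-\gamma},\qquad\|\E_UD_s\|_2\le C(s\delta)^{q/2}s^{-\gamma-1/2}.
\]
As $q/2>\gamma+1/2$, both sums over $s\le1/\delta$ are dominated by their last term.
\end{proof}

\begin{lemma}\label{transv}
Let $U$ be a sector of width $\delta$. Let $A,B\subset U$ be unions of sectors of width $\delta/4$, with $|\sin(\theta-\theta')|\ge\delta/4$ on $A\times B$. Then $\|\Delta_A\Delta_BX_U\|_p\le CR\delta^\iota$.
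\end{lemma}

\begin{proof}
It is enough to show that, for every $s\ge1/\delta$,
\begin{equation}\label{goal}
\Big\|\int_{B_R}\Delta_A\Delta_BF_s(x)\,dx\Big\|_p\le CRs^{-\iota}.
\end{equation}
Let $Y$ be either $|\mathcal RF_s|^2$ or $|\mathcal R_A\mathcal R_B\Delta_A\Delta_BF_s|^2$, where $|\cdot|$ is the Hilbert norm. It is $V_{4s}$-measurable. Meyer's inequalities, Fubini's theorem and Lemma \ref{pieces} give $\E Y\le C\delta s^{-2\gamma}$ and $\|Y\|_{p'/2}\le Cs^{-2\gamma}$. With $K=s^{2\iota-2\gamma}$,
\[
\|Y\mathbf 1_{Y>K}\|_{p/2}\le K^{1-p'/p}\|Y\|_{p'/2}^{p'/p}\le Cs^{-2\gamma-1}\le C\delta s^{-2\gamma}.
\]
Lemma \ref{mult}(c) then yields
\begin{equation}\label{sq}
\Big\|\int_{B_R}Y(x)\,dx\Big\|_{p/2}^{1/2}\le CRs^{\iota-\gamma}\max(\delta,s/R)^{1/2}.
\end{equation}

We also need the following fact. If $\Pi_x$ are orthogonal projections with $\int\Pi_x\,dx\le\lambda\,\mathrm{Id}$, and $v_x$ lies in the range of $\Pi_x$, then $|\int v_x\,dx|^2\le\lambda\int|v_x|^2dx$. This follows by duality and Cauchy--Schwarz.

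Suppose that $s\le\delta R$. The integral in \eqref{goal} is centered separately in the variables of $\hh_A$ and in those of $\hh_B$. Applying Meyer's inequalities twice, its norm is at most $C\|\int_{B_R}v_x\,dx\|_p$, where $v_x=\mathcal R_A\mathcal R_B\Delta_A\Delta_BF_s(x)$. This vector lies in the range of $P_x^A\otimes P_x^B$, formed with $V_{4s}$, and $|v_x|^2=Y(x)$. By Lemma \ref{mult}(b) and \eqref{sq}, the left side of \eqref{goal} is at most
\[
Cs\delta^{-1/2}\cdot Rs^{\iota-\gamma}\delta^{1/2}=CRs^{-\iota}.
\]

Suppose that $s>\delta R$. We discard the bounded operator $\Delta_A\Delta_B$ and argue in the same way with $v_x=\mathcal RF_s(x)$ and Lemma \ref{mult}(a). The bound is $C(Rs)^{1/2}\cdot Rs^{\iota-\gamma}(s/R)^{1/2}=CRs^{-\iota}$.
\end{proof}

Since $F$ and $B_R$ are rotation invariant, these bounds also hold for arbitrarily rotated sectors.

\begin{proposition}\label{split}
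Let $U$ be a sector of width $\delta$ with halves $U_1,U_2$, and let $T_U=X_U-X_{U_1}-X_{U_2}$. Then $\|T_U\|_p\le CR\delta^\iota$.
\end{proposition}

\begin{proof}
Note that $T_U=\Delta_{U_1}\Delta_{U_2}X_U$. First let $\delta\le1/2$. Let $U^n$ be the rotated sector of width $2^{-n}\delta$ with the same bisector as $U$. Let $A_n\subset U_1$ and $B_n\subset U_2$ be its two outer quarters. Since $X_{U^n}\to0$ in $L^p$,
\[
T_U=\sum_{n\ge0}\Delta_{U_1}\Delta_{U_2}(X_{U^n}-X_{U^{n+1}})
=\sum_{n\ge0}\Delta_{U_1\cap U^n}\Delta_{U_2\cap U^n}\big(\Delta_{A_n}+\Delta_{B_n}-\Delta_{A_n}\Delta_{B_n}\big)X_{U^n}.
\]
Each term contains one of the factors $\Delta_{A_n}\Delta_{U_2\cap U^n}$ and $\Delta_{U_1\cap U^n}\Delta_{B_n}$. By Lemma \ref{transv}, its norm is at most $CR(2^{-n}\delta)^\iota$.

If $U=\T$, expand $X=\prod_J\big(\Delta_J+(\mathrm{Id}-\Delta_J)\big)X$ over the four sectors $J$ of width $1/4$. Then $T_\T$ is a sum of terms with at least two factors $\Delta_J$. If two of these sectors are not adjacent, Lemma \ref{transv} applies. Otherwise the term is $T_{U'}$ for a rotated sector $U'$ of width $1/2$.
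\end{proof}

\subsection{Normal approximation}

\begin{proposition}\label{clt}
Assume Condition \ref{condF}, and let $\sigma=\|X\|_2$.

\emph{(a)} If $\gamma>2$, then $\sigma\le CR$.

\emph{(b)} If $\gamma\le2$ and $\sigma>0$, then $d_W(X/\sigma,N(0,1))\le C(R/\sigma)^c$, with $c>0$ depending only on $\gamma$.
\end{proposition}

\begin{proof}
Let $S_\delta$ be the sum of the $X_U$ over the sectors of width $\delta$. Then $S_1=X$, and $S_\delta-S_{\delta/2}$ is the sum of $1/\delta$ independent centered variables $T_U$. Hence
\begin{equation}\label{levels}
\|S_\delta-S_{\delta/2}\|_2\le CR\delta^{\iota-1/2}.
\end{equation}
By Lemma \ref{pieces}, $\|S_\delta\|_2\to0$ as $\delta\to0$. If $\gamma>2$, then $\iota>1/2$, and summing \eqref{levels} proves (a).

For (b) we may assume that $\sigma/R$ is large. Take $p=2/\iota\ge4$, and put $m(\delta)=\delta^{-\iota}\|X_U\|_p$ for $U$ of width $\delta$. By orthogonality, $\|X_U\|_2^2\le\delta\sigma^2$. By Proposition \ref{split}, $X_U$ differs by at most $C2^nR\delta^\iota$ in $L^p$ from the sum of the $2^n$ independent variables $X_{U'}$, where $U'\subset U$ has width $2^{-n}\delta$. Rosenthal's inequality for independent centered variables,
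\[
\Big\|\sum_i\xi_i\Big\|_p\le C_p\Big(\sum_i\|\xi_i\|_2^2\Big)^{1/2}+C_p\Big(\sum_i\|\xi_i\|_p^p\Big)^{1/p},
\]
therefore gives
\[
m(\delta)\le C2^n\sigma+C_p2^{-n\iota/2}m(2^{-n}\delta).
\]
For fixed $R$, $\sup_\delta m(\delta)$ is finite by Lemma \ref{pieces}. Choosing $n$ with $C_p2^{-n\iota/2}\le1/2$, we get $\|X_U\|_p\le C\sigma\delta^\iota$. Thus $\sum_U\E|X_U|^p\le C\sigma^p\delta$, and by H\"older's inequality
\[
\sum_U\E|X_U|^3\le C\sigma^3\delta^{1/(p-2)} .
\]
By \eqref{levels}, $\|X-S_\delta\|_2\le CR\delta^{-1/2}$. Choose $\delta$ comparable to $R/\sigma$, so that $\Var S_\delta\ge\sigma^2/2$. For a normalized sum of independent centered variables, the Wasserstein distance to $N(0,1)$ is at most a constant times the sum of the third absolute moments \cite[Chapter 4]{CGS}. Hence
\[
d_W(X/\sigma,N(0,1))\le C\delta^{1/(p-2)}+C(R/\sigma)^{1/2}.\qedhere
\]
\end{proof}

\section{Nearly circular domains}\label{secround}

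In this section $w=w_\rho$ with $\rho=j+\eps$, and we take $t=\eps$ in \eqref{defG}. We write $L=\log(1/\eps)$. Constants do not depend on $\eps$.

\begin{proposition}\label{round}
As $\eps\downarrow0$, $0<\E G=O(\eps^A)$ for every $A$, and the number \eqref{defkappa} satisfies $\kappa\sim-\frac16(L/\log L)^2\,\E G$.
\end{proposition}

\subsection{Linearization}

Write $f=a_0J_0+v$, where $J_0$ stands for $J_0(|\cdot|)$, and define
\[
\eta:=\|v/a_0\|_{C^2(B_3)},\qquad h(\varphi):=\frac{v(jk_\varphi)}{a_0J_1(j)}=\sum_{m\ne0}\frac{a_mJ_m(j)}{a_0J_1(j)}e^{im\varphi}.
\]
If $\eta$ is small, the nodal set in $B_3$ is a single curve $r=j+h(\varphi)+O(\eta^2)$. It bounds a domain $\Omega$ with
\begin{equation}\label{lin}
d_\Omega=2j+O(\eta),\qquad c_\Omega=\zeta(h)+O(\eta^2),\qquad\rad\Omega=j+\varrho(h)+O(\eta^2),
\end{equation}
where
\[
\zeta(h)=\frac1\pi\int_0^{2\pi}h(\varphi)k_\varphi\,d\varphi,\qquad\varrho(h)=\min_{z\in\R^2}\max_\varphi\big(h(\varphi)-z\cdot k_\varphi\big).
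\]
The last expansion in \eqref{lin} comes from $|(j+h)k_\varphi-z|=j+h-z\cdot k_\varphi+O(\eta^2)$ for $|z|=O(\eta)$. The functional $\varrho$ is convex, positively homogeneous, and $1$-Lipschitz for the uniform norm.

Let $\mathcal A$ be the event that $|a_m|\le L^2(1+|m|)$ for all $m$. Then $\P(\mathcal A^c)\le e^{-cL^4}$.

\begin{lemma}\label{rigid}
Every domain contributing to $G$ lies in $B_{j+C\eps}$, and there is at most one. Uniformly on $\mathcal A\cap\{G\ne0\}$,
\[
\|v\|_{C^2(B_3)}\le\eps^{1-o(1)}\max(|a_0|,\eps).
\]
\end{lemma}

\begin{proof}
By \eqref{FK}, a contributing domain $\Omega$ fills its circumscribed disc up to area $O(\eps)$. So the center of that disc is within $O(\eps)$ of $c_\Omega$, and $c_\Omega=O(\eps)$. Thus $\Omega\subset B_{j'}$ with $j'=j+C\eps$, and \eqref{FK} leaves no room for a second domain.

For $u=\sum_mu_mJ_m(r)e^{im\varphi}$ let $[u]_K=\sup_m|u_m|K^{|m|}/|m|!$. For $m\ge1$, $J_m(r)$ is comparable to $(r/2)^m/m!$, uniformly in $r\in[1,j]$, and $|J_m(r)|\le(r/2)^m/m!$ for all $r\ge0$. It follows that $\|u\|_{C^2(B_3)}\le C[u]_2$, and that for every $\alpha\in\R$
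\begin{equation}\label{norms}
[v]_{1/2}\le C\|f-\alpha J_0\|_{L^2(B_2)},\qquad[v]_{1/2}\le C|a_0|\sup_m|\hat h(m)| .
\end{equation}
For each $b\in(0,1)$ there is $K$ with $[u]_2\le[u]_{1/2}^{1-b}[u]_K^b$, and on $\mathcal A$ we have $[f]_K\le C_KL^2$. Hence, on $\mathcal A$, for $u\in\{f,v\}$ and $y\ge\eps^4$,
\begin{equation}\label{interp}
[u]_{1/2}\le y\quad\Longrightarrow\quad\|u\|_{C^2(B_3)}\le\eps^{-o(1)}y .
\end{equation}

If $[f]_{1/2}\le\eps^2$, the lemma follows from \eqref{interp}. Assume that $[f]_{1/2}>\eps^2$. The function $f\mathbf 1_\Omega\in H_0^1(B_{j'})$ has Rayleigh quotient $1$. The first Dirichlet eigenvalue of $B_{j'}$ is $1-O(\eps)$, and the second exceeds $2$. So $f\mathbf 1_\Omega$ is within relative $L^2$-distance $C\sqrt\eps$ of a multiple of $J_0(j|x|/j')$. Since $B_{j'}\setminus\Omega$ has area $O(\eps)$, there is $\alpha$ with
\[
\|f-\alpha J_0\|_{L^2(B_2)}\le C\sqrt\eps\,\|f\|_{C^0(B_3)}\le\eps^{1/2-o(1)}[f]_{1/2}.
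\]
As $[f]_{1/2}=\max(|a_0|,[v]_{1/2})$, \eqref{norms} and \eqref{interp} give $[f]_{1/2}=|a_0|$ and $\eta\le\eps^{1/3}$.

Thus $\partial\Omega$ is the curve $r=j+h+O(\eta^2)$, and $h\le C(\eps+\eta^2)$. Since $h$ has mean zero, its $L^1$-norm, and hence each of its Fourier coefficients, is $O(\eps+\eta^2)$. Using \eqref{norms} and \eqref{interp} again, we get $\eta\le\eps^{-o(1)}(\eps+\eta^2)$. Therefore $\eta\le\eps^{1-o(1)}$.
\end{proof}

Fix $\vartheta\in(0,1/10)$, and let $\eps$ be small depending on $\vartheta$. Put
\[
M=\lfloor(1+4\vartheta)L/\log L\rfloor,\qquad M_1=\lfloor(1-2\vartheta)L/\log L\rfloor .
\]
By Stirling's formula,
\begin{equation}\label{stirling}
\sum_{m>M}(1+m)J_m(j)\le\eps^{1+3\vartheta},\qquad J_m(j)\ge\eps^{1-\vartheta}\quad(1\le m\le M_1).
\end{equation}
Let $h_M$ be the part of $h$ with frequencies $|m|\le M$. Let $\mathcal C$ be the convex set of real trigonometric polynomials $u$ of degree at most $M$ and mean zero such that $\varrho(u)<\eps$ and $|\zeta(u)|<2j\eps$.

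Every $u\in\mathcal C$ has all its Fourier coefficients $O(\eps)$. Indeed, for some $z$ the mean-zero function $u-z\cdot k_\varphi$ is at most $\eps$, which controls $|m|\ge2$, while $\zeta(u)$ controls $|m|=1$. We compare the two bounded variables
\[
G_1:=(2j\eps)^2G,\qquad G_0:=\psi\Big(\frac{\zeta(h_M)}{2j\eps}\Big)\mathbf 1_{h_M\in\mathcal C}.
\]

\begin{lemma}\label{model}
We have $\E G_0\ge e^{-L^2}$ and $\E|G_1-G_0|\le\eps^{\vartheta/2}\,\E G_0$.
\end{lemma}

\begin{proof}
Let $P=\P(h_M\in\mathcal C)$. If $|a_0|\ge1$ and $|a_m|\le c\eps$ for $1\le m\le M$, then $h_M\in\mathcal C$. Hence $P\ge c(c\eps)^{2M}$. Given $a_0$, $h_M$ is a centered Gaussian vector of dimension $2M$, whose density decreases along rays. Therefore
\begin{equation}\label{dil}
\P(h_M\in\lambda'\mathcal C)\le(\lambda'/\lambda)^{2M}\,\P(h_M\in\lambda\mathcal C),\qquad0<\lambda\le\lambda'.
\end{equation}
As $G_0\ge c/M$ when $h_M\in(1-1/M)\mathcal C$, we get $\E G_0\ge cP/M\ge e^{-L^2}$. In particular, the event $\mathcal A^c$ is negligible. Put $\tau=C\eps^\vartheta$. It remains to show that $\E[|G_1-G_0|;\mathcal A]\le CM\tau P$.

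\emph{The case $|a_0|\le\eps^\vartheta$.} Since $\P(h_M\in\mathcal C\,|\,a_0)$ is a non-decreasing function of $|a_0|$, the contribution of $G_0$ is at most $C\eps^\vartheta P$. If $G_1\ne0$, Lemma \ref{rigid} gives $\|v\|_{C^2(B_3)}\le\eps^{1+\vartheta/2}$. The latter event is independent of $a_0$, and together with $|a_0|\ge1$ it implies $h_M\in\mathcal C$. So it has probability at most $CP$, and $G_1$ also contributes at most $C\eps^\vartheta P$.

\emph{The case $|a_0|>\eps^\vartheta$.} On $\mathcal A$, \eqref{stirling} gives $\|h-h_M\|_\infty\le\eps^{1+\vartheta}$. If $G_1\ne0$, then $\eta\le\eps^{1-o(1)}$ by Lemma \ref{rigid}. The same holds if $G_0\ne0$, by \eqref{norms} and \eqref{interp}, because all Fourier coefficients of $h$ are then $O(\eps)$. Hence \eqref{lin} yields
\[
|G_1-G_0|\le C\tau\mathbf 1_{h_M\in(1+\tau)\mathcal C}+C\mathbf 1_{h_M\in(1+\tau)\mathcal C\setminus(1-\tau)\mathcal C}.
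\]
By \eqref{dil}, the right side has expectation at most $CM\tau P$.
\end{proof}

\subsection{Proof of Proposition \ref{round}}

\begin{proof}
By Lemma \ref{model}, $(2j\eps)^2\E G\sim\E G_0>0$. For each fixed $n$, $G_0\ne0$ forces $|a_m|\le C_n\eps|a_0|$ for $1\le m\le n$, an event of probability $O(\eps^{2n})$. This proves the first assertion.

Let $K_s$ be the Dirichlet kernel of degree $s$, and let
\[
b_s=Z(K_s)=\sum_{|m|\le s}i^{-m}a_m,\qquad\overline{b_s}=Z(K_s(\cdot+\pi)).
\]
Let $\mathcal P_s$ be the Wick product of $b_s,b_s,\overline{b_s},\overline{b_s}$. Since $\E|b_s|^2=2s+1$ and $\E b_s^2=\pm1$,
\begin{equation}\label{wick}
\mathcal P_s=|b_s|^4-4(2s+1)|b_s|^2+2(2s+1)^2+O(1+|b_s|^2).
\end{equation}
The number $\frac1{24}\E[G\mathcal P_s]$ is the value at $(0,\pi,0,\pi)$ of the partial Fourier sum of $g$ over the frequencies in $[-s,s]^4$. By \eqref{exprate} and Cauchy--Schwarz, it differs from $\kappa$ by at most $C\eps^{-C}e^{-cs}$. For $s=\lceil L^3\rceil$ this error is $o(\E G_0)$.

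Next apply H\"older's inequality with exponents $s$ and $s/(s-1)$. Hypercontractivity gives $\|\mathcal P_s\|_s\le Cs^4$, so by Lemma \ref{model}
\[
|\E[(G_1-G_0)\mathcal P_s]|\le Cs^4\big(\eps^{\vartheta/2}\E G_0\big)^{1-1/s}=o(\E G_0).
\]
Finally, $G_0$ is $\mathcal T_M$-measurable and $\E_{\mathcal T_M}\mathcal P_s=\mathcal P_M$. Let $\P^*$ be the probability measure with density $G_0/\E G_0$. We have shown that
\begin{equation}\label{palm}
24(2j\eps)^2\kappa=\big(\E^*[\mathcal P_M]+o(1)\big)\,\E G_0 .
\end{equation}

Put $D=2M+1$. Under $\P^*$ the following hold.
\begin{itemize}
\item The sum $\sum_{|m|\le M}|a_m|^2$ is still a $\chi^2$ variable with $D$ degrees of freedom, because $G_0$ is homogeneous of degree zero.
\item For $1\le|m|\le M_1$ we have $|a_m|\le C\eps^\vartheta|a_0|$, by \eqref{stirling}.
\item Given $a_0$, the law of $(a_1,\dots,a_M)$ has a log-concave density with respect to the original Gaussian law, and it is centered by rotation invariance. By \cite[Theorem 5.1]{BL}, the centered absolute moments of order at least one of any linear form under such a law are at most the Gaussian ones. Hence
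\[
\Big\|\sum_{M_1<|m|\le M}i^{-m}a_m\Big\|_{L^4(\P^*)}^2+\Big\|\sum_{M_1<|m|\le M}|a_m|^2\Big\|_{L^2(\P^*)}\le C(M-M_1)\le C\vartheta D,
\]
with an absolute constant $C$.
\end{itemize}
For small $\eps$, these facts give $\|a_0^2-D\|_{L^2(\P^*)}\le C\vartheta D$, and then $\big\||b_M|^2-D\big\|_{L^2(\P^*)}\le C\sqrt\vartheta\,D$. By \eqref{wick},
\[
\E^*[\mathcal P_M]=D^2\big(1-4+2+O(\sqrt\vartheta)\big)=-4\Big(\frac L{\log L}\Big)^2\big(1+O(\sqrt\vartheta)\big).
\]
Insert this in \eqref{palm}, let $\eps\to0$, and then let $\vartheta\to0$.
\end{proof}

\section{Proofs of the main results}\label{secproofs}

Chaotic projections are bounded on $L^p$ for $1<p<\infty$ and commute with the operators $\E_V$. By Proposition \ref{approx}, $F=\sum_{q\ge4}G[q]$ therefore satisfies Condition \ref{condF} with $q=4$ and $\gamma=1+\beta/2$. By Lemma \ref{dens} and Proposition \ref{second},
\begin{equation}\label{WX}
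\Big\|\mathcal W_R(w)-\E\mathcal W_R(w)-\int_{B_R}F(x)\,dx\Big\|_2\le CR .
\end{equation}

\subsection{Proof of Theorem \ref{due}}

\begin{proof}
If $w$ is local, $\sum_{q\ge6}G[q]$ satisfies Condition \ref{condF} with $q=6$ and $\gamma=9/4$. By Proposition \ref{clt}(a), its integral over $B_R$ is $O(R)$ in $L^2$. Together with \eqref{WX} and Proposition \ref{fourth}, this proves \eqref{red}, with $\kappa(w)$ given by \eqref{defkappa}, and the variance asymptotics.

Formula \eqref{red} determines $\kappa(w)$, so $\kappa(w)$ does not depend on $t$. By Lemma \ref{dens}, $\nu(\rho)=\E G$ for $w=w_\rho$ and every $t$. Proposition \ref{round} now gives the bounds on $\nu(\rho)$ and \eqref{kappa}. In particular, $\kappa(w_\rho)<0$ for $\rho$ close to $j$. The last assertion follows from $\Corr\big(\mathcal L_R,-\int_{B_R}H_4(f(x))\,dx\big)\to1$, which is proved in \cite{Vid}.
\end{proof}

\subsection{Proof of Theorem \ref{tre}}

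\begin{proof}
The bound \eqref{dW} is trivial unless $\sigma_R(w)/R$ is large, and in that case it follows from \eqref{WX} and Proposition \ref{clt}(b). If $w\notin\mathcal E$, then $\sigma_R(w)/R\to+\infty$ by \eqref{WX}, the orthogonality of chaoses, and Proposition \ref{lower}. By \eqref{Ekappa} and Theorem \ref{due}, $w_\rho\notin\mathcal E$ for $\rho$ close to $j$, so $\mathcal E$ is proper.
\end{proof}

\subsection{Proof of Theorem \ref{uno}}

\begin{proof}
We have $\mathcal N_R(\rho)=\mathcal W_R(1-w_\rho)$. Let $\mathcal E'$ be the linear space of admissible weights with $\sigma_R(w)^2=o(R^2\log R)$. By \eqref{Ekappa} and Theorem \ref{due}, $\kappa$ vanishes on the local weights in $\mathcal E$ and on those in $\mathcal E'$.

Suppose that one of these two spaces contains $1-w_{\rho_n}$ for a sequence $\rho_n\downarrow j$. Then it contains the local weights $w_{\rho_n}-w_{\rho_1}$, so $\kappa(w_{\rho_n})$ does not depend on $n$. This is impossible, because by Theorem \ref{due} the numbers $\kappa(w_{\rho_n})$ are eventually non-zero and tend to zero.

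Hence there is $\rho_0>j$ such that $1-w_\rho\notin\mathcal E\cup\mathcal E'$ for all $\rho\in(j,\rho_0)$. The conclusion follows from Theorem \ref{tre} and the definition of $\mathcal E'$.
\end{proof}

\appendix

\section{Proofs of technical lemmas}

\begin{proof}[Proof of Lemma \ref{basic}]
(a) The first assertion is Fernique's theorem. The number of zeros of $f$ on a segment has all moments \cite[Theorem 3.6]{AW}, and Crofton's formula transfers this to $\mathcal L_1$.

(b) We may assume that $\|f\|_{C^2(B_2)}\le\tau^{-1/6}$. Then the event forces $|f|,|\nabla f|\le C\tau^{5/6}$ at one of the $C\tau^{-2}$ points of a $\tau$-net. At each point this has probability $O(\tau^{5/2})$.

(c) Split $\T$ into four arcs, on each of which one coordinate of $k_\theta$ has derivative bounded away from zero. For each arc, apply Plancherel's theorem on the lines parallel to the corresponding axis, and integrate over the lines that meet $B_R$.
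\end{proof}

\begin{lemma}\label{anti}
Uniformly for $\rho$ in a compact subset of $[j,\infty)$, the probability that some nodal domain has circumcenter in $B_1$ and $|\rad\Omega-\rho|\le\tau$ is at most $C\tau^c$.
\end{lemma}

\begin{proof}
The values and gradients of $f$ at distinct points $x_l$ form a non-degenerate Gaussian vector. Indeed, a relation $\sum_lP_l(\theta)e^{ik_\theta\cdot x_l}=0$ with trigonometric polynomials $P_l$ extends to complex $\theta$. As $\operatorname{Im}\theta\to\infty$ with generic real part, the ratios of the exponentials tend to $0$ or $\infty$ doubly exponentially, so all the $P_l$ vanish.

Consider $f$ and its tangential derivative at two or three points of a circle of radius $\rho$. The determinant of their covariance matrix is real-analytic in $\rho$ and in the angles, and it vanishes only when two points coincide. By \L ojasiewicz's inequality it is at least $cu^C$ when the angles are $u$-separated.

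The boundary of $\Omega$ touches the circumscribed circle at two or three points whose convex hull contains the center. At these points $f$ and its tangential derivative vanish. Given $u\ge\sqrt\tau$, there are thus either three $u$-separated contact points, or two contact points within an angle $u$ of being antipodal. We may assume that the $C^2$-norm of $f$ on the relevant disc is at most $\Lambda=\log(1/\tau)$. Move the center and the angles to a $\tau$-net, and replace the radius by $\rho$. The six, respectively four, quantities that vanished become $O(\tau\Lambda)$. The probability is therefore at most
\[
C\tau^{-5}u^{-C}(\tau\Lambda)^6+Cu\tau^{-4}(\tau\Lambda)^4+Ce^{-c\Lambda^2}.
\]
Take for $u$ a small power of $\tau$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stab}]
By \eqref{FK}, $|G^{(r)}|\le C(r/t)^2$ for every solution of the Helmholtz equation. So we may assume that $p=1$ and that $\tau:=\eta^{1/20}$ is small. By Sobolev's inequality, $\E\|f-f_V\|_{C^2(B_{6r})}\le Cr\eta$. By Lemmas \ref{basic} and \ref{anti}, outside an event of probability $Cr^2\tau^c$, on $B_{6r}$ we have
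\[
\|f\|_{C^2}\le\tau^{-1},\qquad\|f-f_V\|_{C^2}\le\tau^{10},\qquad\max(|f|,|\nabla f|)>\tau,
\]
and no nodal domain of $f$ in $B_{6r}$ has circumradius within $\tau$ of one of the finitely many thresholds of $w$.

Put $f_u=f+u(f_V-f)$ for $0\le u\le1$. Take the vector field $-(f_V-f)\nabla f_u/|\nabla f_u|^2$ and multiply it by two smooth cut-offs. The first is a function of $f/\tau$, equal to $1$ where $|f|\le\tau/4$ and to $0$ where $|f|\ge\tau/2$. The second equals $1$ on $B_{5r}$ and vanishes outside $B_{6r}$. The resulting field has $C^1$-norm $O(\tau^7)$, so its time-one map $\Phi$ satisfies $\|\Phi-\mathrm{id}\|_{C^1}\le\tau$.

Inside $B_{5r}$ the flow transports the zero sets of the functions $f_u$. Every domain contributing to $G^{(r)}$ lies in $B_{4r}$, so $\Omega\mapsto\Phi(\Omega)$ matches the terms of $G^{(r)}(f)$ and $G^{(r)}(f_V)$. Under $\Phi$, barycenters and diameters change by $O(r\tau)$, regular weights change by $O(r^C\tau^a)$, and the indicators in $w$ do not change. There are $O(r^2)$ terms, so the two sums differ by at most $C(r/t)^C\tau^c$.
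\end{proof}

\end{document}
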